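\documentclass[11pt,a4paper,twoside]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\co}{\colon\thinspace}
\newcommand{\inv}{^{-1}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\length}{\operatorname{length}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\title{Stable norms vs computable norms \\ in many degrees of freedom}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $K$ be a symmetric convex body in $\R^k$. We attach to $K$ an exponent $\theta(K)$, which measures the time needed to produce its points with a short program and little memory. If $\theta(K)<1$, then $K$ is the unit ball of the stable norm of a $C^\infty$ Riemannian metric on any closed manifold of large dimension and first Betti number $k$. If $\theta(K)>1$, this happens in no dimension. With $C^r$ metrics every body occurs once the dimension exceeds a universal constant times $rk$, and this order of magnitude is optimal for $k\geq 2$.
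\end{abstract}
\maketitle

\section{Introduction}
\subsection{Motivation}
Mather's $\beta$-function of a Tonelli Lagrangian (\cite{Mather91}) is a convex function on the first homology of the configuration space, whose flats and corners reflect the shape of the Aubry and Mather sets. For a Riemannian metric it is half the square of the stable norm. In two degrees of freedom it is severely constrained:
\begin{itemize}
\item on the two-torus the stable norm is strictly convex, and differentiable in every irrational direction (\cite{Mather90}, \cite{Bangert94})
\item on an orientable surface of higher genus it is neither strictly convex nor differentiable in the rational directions (\cite{gafa}); for general Lagrangians, the rational flats and their Aubry sets are described by Massart in \cite{AvsM}
\item a Lagrangian on the two-torus whose $\beta$-function is $C^1$ is $C^0$-integrable (\cite{MS}).
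\end{itemize}

One would like to know which constraints survive in many degrees of freedom, that is, which norms are stable norms. Several of the questions collected in \cite{HDR} are instances of this inverse problem. In dimension at least three, the method of Hedlund (\cite{Hedlund}, \cite{Bangert90}) yields polytopes with vertices in rational directions as unit balls (\cite{BB}, \cite{Jotz}). Burago, Ivanov and Kleiner (\cite{BIK}) proved that some differentiability persists at irrational points on tori, and gave examples of finite smoothness where it is only partial. A density result for the two-torus is in \cite{MPS}. For recent work on stable norms in higher homological degree, see \cite{MNS} and \cite{Nguyen}.

We show that when the dimension is large, no geometric or arithmetic constraint is left. In finite smoothness every norm is a stable norm. For $C^\infty$ metrics there is a constraint of another nature: the norm must be easy enough to compute. We determine how easy, up to one critical value of an exponent. Answers of this kind are known for Dehn functions of groups (\cite{SBR}) and for entropies of multidimensional subshifts (\cite{HM}).

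Several ingredients of the proof come from elsewhere. Confining minimizers to tubes is Hedlund's idea, and making the orbits of a given vector field minimizing is Ma\~n\'e's (\cite{Mane92}). Stacks are coded by affine maps as in \cite{Moore}; see \cite{Tao} for computation in Hamiltonian systems. Memories in which the deeper layers are visited less often go back to \cite{HS}, and hierarchical protection against faults to \cite{Gacs}. The counting arguments follow the entropy method of Vitushkin and Kolmogorov (see \cite{KT}). The difficulty specific to our problem is that the stable norm involves all curves, not just those which compute correctly, and that a $C^\infty$ metric can put only very low barriers between nearby states.

\subsection{Definitions and precise statements}
Manifolds are smooth, closed and connected. Let
\begin{itemize}
\item $M$ be a manifold with first Betti number $k\geq 1$
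\item $H_1(M,\R)$ be identified with $\R^k$, the integer classes going to $\Z^k$
\item $g$ be a Riemannian metric on $M$.
\end{itemize}
For $h\in\Z^k$, let $\ell(h)$ be the infimum of the lengths of the closed curves of class $h$. The limit $\lim_{j\to\infty}\ell(jh)/j$ extends to a norm on $\R^k$, the stable norm. We call its unit ball the \emph{stable ball} of $g$. It is a \emph{body}, by which we mean a compact convex set with non-empty interior, symmetric about the origin. We use the sup norm $|\cdot|$ on $\R^k$, and the Hausdorff distance between compact sets.

Our model of computation is elementary. Consider a finite list of bits. An \emph{instruction} consists of two places in the list and a relation between $\{0,1\}^2$ and itself. To execute it is to replace the two bits by any pair related to them; if there is none, the run aborts. Thus an instruction may compute a bit, guess a bit, or require that a bit be $1$. A \emph{program} is a finite list of instructions, and its \emph{size} is their number. Some of the bits are designated as the binary digits of a vector of $\R^k$, the \emph{output}. Given a program $\Pi$ and an integer $T\geq 1$, let $\mathrm{Out}(\Pi,T)$ be the set of outputs of the runs which start with all bits equal to $0$, execute $\Pi$ exactly $T$ times, and do not abort.

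The \emph{exponent} $\theta(K)\in[0,\infty]$ of a body $K$ is the infimum of the numbers $\theta\geq 0$ with the following property: there exist a constant $C$ and, for every large integer $l$, a program $\Pi_l$ and an integer $T_l$, such that
\begin{itemize}
\item $\Pi_l$ uses at most $Cl$ bits and has size $2^{o(l)}$
\item $T_l\leq 2^{\theta l}$
\item $\mathrm{Out}(\Pi_l,T_l)$ lies within Hausdorff distance $2^{-l}$ of $K$.
\end{itemize}
In other words, precision $\epsilon$ is reached with memory $O(\log 1/\epsilon)$, a program of size $\epsilon^{-o(1)}$, and time $\epsilon^{-\theta-o(1)}$. No relation is required between the programs $\Pi_l$, so they may contain the digits of arbitrary real constants.

\begin{theorem}\label{smooth}
Let $K$ be a body in $\R^k$.
\begin{itemize}
\item If $\theta(K)<1$, there exists $n(K)$ such that every manifold of dimension at least $n(K)$ and first Betti number $k$ carries a $C^\infty$ Riemannian metric whose stable ball is $K$.
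\item If $\theta(K)>1$, then $K$ is not the stable ball of any $C^\infty$ Riemannian metric on any manifold.
\end{itemize}
\end{theorem}

\begin{theorem}\label{finite}
There is a universal constant $C$ with the following property. Let $r\geq 2$ be an integer and let $M$ be a manifold with first Betti number $k$.
\begin{itemize}
\item If $\dim M\geq Crk$, every body in $\R^k$ is the stable ball of a $C^r$ Riemannian metric on $M$.
\item If $\dim M<r(k-1)/2$, the stable balls of the $C^r$ Riemannian metrics on $M$ form a meagre set of bodies.
\end{itemize}
\end{theorem}

\begin{corollary}\label{examples}
Each of the following norms on $\R^k$ is the stable norm of a $C^\infty$ metric on every manifold of large enough dimension and first Betti number $k$:
\begin{itemize}
\item any norm which is $C^\infty$ away from the origin
\item any norm with a semi-algebraic unit ball
\item the $\ell^p$ norm, for any real $p\geq 1$
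\item any norm $\sum_{j\geq1}2^{-j}|f_j|$, where $(f_j)$ is a bounded sequence of linear forms.
\end{itemize}
On the other hand, for $k\geq 2$, a Baire generic norm on $\R^k$ is not the stable norm of any $C^\infty$ metric.
\end{corollary}

We do not settle the critical case $\theta(K)=1$. Note also that the existence statements need a dimension much larger than $k$, so they do not apply to tori.

The paper is organized as follows. In Section \ref{memory} we build a smooth system with an infinite memory, in which corrupting the $n$-th cell has a cost that is no less than exponentially small in $n$. In Section \ref{main} we program this memory so that it checks, at all scales, that the mean velocity lies in $K$, and we prove both theorems. Section \ref{ex} proves the corollary. Appendix \ref{programs} contains the facts about programs that we use, Appendix \ref{clock} the construction of a clock, and Appendix \ref{metrics} the passage from discrete systems to metrics.

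\section{A memory which is expensive to corrupt}\label{memory}
\subsection{Switched systems}
A \emph{switched system} of class $C^r$ on $\R^d$, where $2\leq r\leq\infty$, consists of a finite set $\Sigma$ of symbols and, for each $\sigma\in\Sigma$,
\begin{itemize}
\item an orientation-preserving $C^\infty$ diffeomorphism $F_\sigma$ of $\R^d$
\item a $C^r$ function $W_\sigma\co\R^d\to[0,\infty)$
\item a vector $s_\sigma\in\Z^k$, called the \emph{step}.
\end{itemize}
A \emph{pseudo-orbit} of length $T$ is any sequence $(\sigma_t,z_t)_{0\leq t<T}$ in $\Sigma\times\R^d$. Its \emph{jumps} are the Euclidean distances $e_t$ between $z_{t+1}$ and $F_{\sigma_t}(z_t)$, with $e_{T-1}:=0$. Its \emph{cost} is
\[
E:=\sum_{t<T}\left(W_{\sigma_t}(z_t)+e_t^2\right).
\]
A \emph{free orbit} is an infinite sequence all of whose initial segments have cost zero. We say the system \emph{realizes} the body $K$ if there exist a positive integer $p$, a constant $C$ and a compact set $Z\subset\R^d$ such that
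\begin{itemize}
\item[(R1)] every pseudo-orbit satisfies $\dist\left(\sum_{t<T}s_{\sigma_t},\frac{T}{p}K\right)\leq C(1+E)$
\item[(R2)] for every $v\in K$, some free orbit in $Z$ has $\frac1T\sum_{t<T}s_{\sigma_t}\to v/p$.
\end{itemize}
The next statement is proved in Appendix \ref{metrics}.

\begin{proposition}\label{metric}
If a switched system of class $C^r$ on $\R^d$ realizes $K$, then every manifold of dimension at least $d+3$ and first Betti number $k$ carries a $C^r$ metric whose stable ball is $K$.
\end{proposition}

\subsection{An infinite tower of Hanoi}
Our memory has cells $1,2,3,\ldots$, piled on three pegs indexed by $\Z/3$. A cell is harder to corrupt when it is near the top of its peg, and it can only be read at the top. So each cell must come to the top often, without ever burying the earlier cells deeply.

For $i\geq1$, call \emph{disc} $i$ the set of the $2i-1$ cells $n$ with $(i-1)^2<n\leq i^2$. Let $i(n)$ be the disc of cell $n$; note that $i(n)^2\leq 2n$. Set
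\[
H_0:=1,\qquad H_i:=(6i-2)H_{i-1},
\]
so $H_i\equiv1 \pmod 3$. At time $0$ all cells are on peg $0$, in increasing order from the top. The other two pegs carry infinite piles of dummy cells. We say a time $t\geq0$ is a \emph{move} if
\[
t\equiv(3h-1)H_{i-1}\pmod{H_i}\quad\mbox{for some } i\geq 1,\ 1\leq h\leq 2i-1 .
\]
If $t$ is a move, then between $t$ and $t+1$ the top cell of peg $t+1$ is put on peg $t+2$. Otherwise nothing happens.

\begin{lemma}\label{hanoi}
For every $i\geq 1$,
\begin{itemize}
\item at a time $t$ divisible by $H_i$, the discs $1,\ldots,i$ form the top of peg $t$, in this order
\item a move at a time divisible by $H_{i-1}$ but not by $H_i$ displaces a cell of disc $i$, and the order of this disc is reversed from one multiple of $H_i$ to the next
\item no cell of disc $i$ ever lies above a cell of a smaller disc.
\end{itemize}
\end{lemma}
\proof
Assume the lemma holds for smaller values of $i$, and that the first item holds at time $uH_i$, as it does for $u=0$. A move at time $uH_i$ does not touch peg $u$. The moves at times not divisible by $H_{i-1}$ displace only the smaller discs. The remaining moves before $(u+1)H_i$ occur at the $2i-1$ times $uH_i+(3h-1)H_{i-1}$, which are congruent to $u+2$ modulo $3$. At those times the smaller discs are on peg $u+2$, and a cell goes from peg $u$ to peg $u+1$. So disc $i$ is carried to peg $u+1$ in reverse order, without covering a smaller disc. At time $(u+1)H_i$ the smaller discs are on peg $u+1$ too.
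\qed

Set $Q_n:=H_{i(n)+2}$. Then $Q_n$ divides $Q_{n+1}$, and $Q_n=2^{o(n)}$. Since $H_{i+1}/H_i$ is even, at any time $t$ divisible by $Q_n$ the cells $1,\ldots,n+1$ form the top of peg $t$, in increasing order. Writing $n=(i-1)^2+h$ with $i=i(n)$, we call \emph{slots of position $n$} the times
\[
t\equiv(3h-1)H_{i-1}\pmod{Q_n}.
\]
At such a time cell $n$ is moved, and cell $n+1$ lies just below it. In particular a slot has only one position.

\subsection{Schedules}
Each cell holds a letter of the alphabet $A:=\{0,1\}^m$. A \emph{schedule} consists of
\begin{itemize}
\item integers $M_n=2^{o(n)}$, such that $Q_n$ divides $M_n$ and $M_n$ divides $M_{n+1}$
\item for each slot of position $n$, a relation between $A^2$ and itself, called its \emph{gate}, which depends only on the time modulo $M_n$
\item an $M_1$-periodic set of slots of position $1$, called \emph{emissions}, and a map $\varsigma\co A\to\{-1,0,1\}^k$
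\item sets $Z_n\subset A^n$, called \emph{tests}. We say there are no tests if $Z_n=A^n$ for all $n$.
\end{itemize}
An \emph{execution} is a family of letters $a_n(t)$ and steps $s_t$, for $n\geq1$ and $t\geq0$, such that
\begin{itemize}
\item[(E1)] $a_n(t+1)=a_n(t)$, unless $t$ is a slot of position $n-1$ or $n$
\item[(E2)] if $t$ is a slot of position $n$, its gate relates $(a_n(t),a_{n+1}(t))$ to $(a_n(t+1),a_{n+1}(t+1))$
\item[(E3)] if $M_n$ divides $t$, then $(a_1(t),\ldots,a_n(t))\in Z_n$
\item[(E4)] $s_t=\varsigma(a_1(t))$ if $t$ is an emission, and $s_t=0$ otherwise.
\end{itemize}

\begin{proposition}\label{hardware}
Let $r\geq2$ be an integer, and let a schedule be given. There exist a constant $C$ and a switched system on $\R^{2+3m}$, of class $C^r$, and of class $C^\infty$ if there are no tests, with the following two properties.

\emph{(i)} The steps of any execution are the steps of a free orbit, which stays in a fixed compact set.

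\emph{(ii)} For any pseudo-orbit of length $T$ and cost $E$, there exist
\begin{itemize}
\item sets $\{0,\ldots,T\}\supset G_1\supset G_2\supset\ldots$ such that
\begin{equation}\label{faults}
\sum_{n\geq 1}2^{-5rn}\,\#\left(\{0,\ldots,T\}\setminus G_n\right)\leq C(1+E)
\end{equation}
\item for $t\in G_n$, a letter $a_n(t)$ and a residue $u_n(t)$ modulo $M_n$, with $u_{n+1}(t)\equiv u_n(t)\pmod{M_n}$ when $t\in G_{n+1}$,
\end{itemize}
such that the following holds on any interval contained in $G_{n+1}$. The residue $u_{n+1}$ increases by one at each step and, if it is taken as the time, the letters and the steps $s_{\sigma_t}$ obey \emph{(E1)--(E4)} for all indices up to $n$.
\end{proposition}

\proof
\textbf{Step 1: the maps.}
By Lemma \ref{adding}, applied to the sequence $M_{2n}$, there exist a compactly supported diffeomorphism $R$ of $\R^2$, an orbit $O=\{o_u \co u\geq 0\}$ of $R$, and a non-increasing sequence $\delta_n=2^{-o(n)}$, such that $o_u$ and $o_{u'}$ are at least $\delta_n$ apart whenever $u\not\equiv u'\pmod{M_{2n}}$. This will be our clock.

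Set $B_\varrho:=[-\varrho,\varrho]^m$, and $\Phi_a(y):=(y+8a)/10$ for $a\in A$, $y\in\R^m$. Each $\Phi_a$ maps each of $B_1,B_2,B_3$ into itself, and the cubes $\Phi_a(B_3)$ are pairwise disjoint. For a word $w=(a_1,\ldots,a_n)$ we write $\Phi_w:=\Phi_{a_1}\cdots\Phi_{a_n}$.

A point of $\R^{2+3m}$ is written $(\zeta,y^0,y^1,y^2)$. When the clock $\zeta$ shows $u$, the register $y^\nu$ stands for peg $u+\nu$. There is a symbol \emph{rest}, with step $0$, and
\[
F(\zeta,y^0,y^1,y^2)=(R\zeta,y^1,y^2,y^0),\qquad Y(\varrho):=B_\varrho\times B_\varrho\times B_\varrho .
\]
The other symbols are the tuples $\sigma=(a,b,a',b',s)\in A^4\times\{-1,0,1\}^k$, with step $s$, and
\begin{eqnarray*}
F_\sigma(\zeta,y^0,y^1,y^2)&=&(R\zeta,\ \Phi_{b'}\Phi_b\inv\Phi_a\inv y^1,\ \Phi_{a'}y^2,\ y^0)\\
Y_\sigma(\varrho)&:=&B_\varrho\times\Phi_a\Phi_b(B_\varrho)\times B_\varrho .
\end{eqnarray*}
We say that $\sigma$ \emph{picks up} the top two cells of peg $u+1$ with the letters $a,b$, \emph{puts down} the second one on the same peg with the letter $b'$, and puts down the first one on peg $u+2$ with the letter $a'$.

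Let $\Sigma(u)$ be the set of symbols allowed at time $u$, defined as follows. If $u$ is not a move, only the rest is allowed. If $u$ is a move but not a slot, we allow the tuples $(a,b,a,b,0)$. If $u$ is a slot, we allow the tuples which obey its gate, with $s=\varsigma(a)$ at emissions and $s=0$ otherwise.

Set $\Sigma_n(u):=\Sigma(u)$ if $H_{i(n)}$ does not divide $u$. If it does, let $\Sigma_n(u)$ be the set of all symbols with step $0$. Then $\Sigma(u)\subset\Sigma_n(u)$. Moreover $\Sigma_n(u)$ depends only on $u$ modulo $M_{2n}$, since it involves only the slots of position at most $i(n)^2$.

\textbf{Step 2: the functions $W_\sigma$.}
Set $\delta'_n:=\delta_n/(4+4\operatorname{Lip}R)$. By mollifying indicator functions we get $C^\infty$ functions with values in $[0,1]$:
\begin{itemize}
\item $\psi_\sigma$, equal to $0$ on $Y_\sigma(1)$ and to $1$ outside $Y_\sigma(2)$
\item $\kappa_n$, equal to $0$ on $O$ and to $1$ at distance at least $\delta'_n$ from $O$
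\item for each set $U$ of residues modulo $M_{2n}$, a function $\chi_{n,U}$, equal to $1$ within $\delta'_n$ of $o_u$ if $u\in U$, and to $0$ at $o_u$ if $u\notin U$
\item $\xi_n$, equal to $0$ on $\bigcup_{w\in Z_n}\Phi_w(B_1)$ and to $1$ outside $\bigcup_{w\in Z_n}\Phi_w(B_2)$; if $Z_n=A^n$ we take $\xi_n=0$ instead.
\end{itemize}
The derivatives of any fixed order of $\kappa_n$ and $\chi_{n,U}$ are $2^{o(n)}$, and the $C^r$ norm of $\xi_n$ is $O(10^{rn})$. Define
\[
W_\sigma:=\psi_\sigma(y)+\sum_{n\geq1}2^{-4rn}\left(\kappa_n(\zeta)+\chi_{n,\{u:\sigma\notin\Sigma_n(u)\}}(\zeta)+\chi_{n,\{u:M_n|u\}}(\zeta)\,\xi_n(y^0)\right).
\]
The series converges in $C^r$, and in $C^\infty$ if there are no tests.

Given an execution, give the dummy cells any fixed letter. Put $\zeta_t=o_t$, and let $y^\nu_t\in B_1$ be the limit of $\Phi_w(0)$ as $w$ runs through the longer and longer words read from the top of peg $t+\nu$. Let $\sigma_t\in\Sigma(t)$ describe what the execution does at time $t$. This is a free orbit, which proves (i).

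\textbf{Step 3: good times.}
Take a pseudo-orbit, and set
\[
\eta_n:=\min\left(\delta'_n,\ 10^{-i(n)^2}/Q_n\right)=10^{-n-o(n)}.
\]
For $0\leq t<T$, consider the following conditions of index $n$:
\begin{itemize}
\item $(y^0_t,y^1_t,y^2_t)\in Y_{\sigma_t}(2)$ and $e_t\leq\eta_n$
\item $\zeta_t$ lies within $\delta'_n$ of some $o_u$; this determines $u$ modulo $M_{2n}$, and we call $u_n(t)$ its residue modulo $M_n$
\item $\sigma_t\in\Sigma_n(u)$
\item if $M_n$ divides $u$, then $\xi_n(y^0_t)<1$.
\end{itemize}
We say $t$ is \emph{$n$-good} if the conditions of indices $1,\ldots,n$ hold. If $n$ is the first index at which a condition fails, then either $W_{\sigma_t}(z_t)\geq2^{-4rn}$ or $e_t>\eta_n$. Since $2^{4r}>100$, we have $2^{-4rn}=O(\eta_n^2)$. Therefore
\[
\sum_n2^{-4rn}\,\#\{0\leq t<T \co t\mbox{ is not $n$-good}\}\leq CE .
\]
Let $G_n$ be the set of $t$ such that $t-Q_n,\ldots,t$ are all $n$-good. These sets are nested, and (\ref{faults}) holds because $Q_n=2^{o(n)}$.

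The residues $u_n(t)$ are compatible because $\delta_n$ is non-increasing. If $t$ and $t+1$ are $n$-good, with clock readings $u$ and $u'$, then the distance from $o_{u'}$ to $o_{u+1}$ is at most $(2+\operatorname{Lip}R)\delta'_n<\delta_n$. So $u'\equiv u+1\pmod{M_{2n}}$.

\textbf{Step 4: the memory is faithful at good times.}
Consider an interval of at most $Q_n+1$ times, all $n$-good. Lift the clock readings to consecutive positive integers $u$, and compare with the tower of Hanoi at time $u$. If $H_{i(n)}$ does not divide $u$, the symbol moves a cell exactly when the tower does. If $H_{i(n)}$ divides $u$, the discs $1,\ldots,i(n)$ are on peg $u$, which no symbol touches. So the cells of these discs are picked up and put down just as in the tower.

Suppose one of these cells is put down, with the letter $a$, at some time in the interval. Until it is picked up again, write the register of its peg as
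\[
\Phi_w\Phi_a(y_*),
\]
where $w$ lists the letters with which the cells now above it were put down. We claim that $y_*$ stays in $B_3$, and that this cell and those above it are picked up with the letters they were put down with.

Indeed, $y_*\in B_2$ before the first jump. By Lemma \ref{hanoi} the word $wa$ has length at most $i(n)^2$, so each jump displaces $y_*$ by at most $10^{i(n)^2}\eta_n\leq1/Q_n$. Putting down another cell does not change $y_*$. When a cell is picked up with a letter $b$, the register lies in $\Phi_b(B_2)$. As long as $y_*\in B_3$, it also lies in $\Phi_{b_0}(B_3)$, where $b_0$ is the first letter of $wa$. So $b=b_0$, and $y_*$ does not change. There are at most $Q_n$ jumps, so the claim follows by induction on time.

For $t\in G_n$, define $a_n(t)$ as the letter with which cell $n$ was put down at the last slot of position $n-1$ or $n$ before $t$. That slot is at most $Q_n$ steps back. When cell $n$ is picked up between two such slots, the time is a move but not a slot, so the cell is put down with the same letter. By the claim, at the next such slot it is picked up with the letter $a_n(t)$. This gives (E1), (E2) and (E4).

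Finally, let $t\in G_n$ have $u_n(t)=0$. The cells $1,\ldots,n$ are then on top of the peg represented by $y^0$, in increasing order. By the claim, $y^0_t\in\Phi_w(B_3)$ with $w=(a_1(t),\ldots,a_n(t))$. These cubes are disjoint for distinct words of length $n$, and $\xi_n(y^0_t)<1$. So $w\in Z_n$, which is (E3).
\qed

\section{Proof of the main theorems}\label{main}
\subsection{Notations}
Scaling a body by a power of $2$ does not change its exponent, and scaling a metric scales its stable ball. So we assume $K\subset[-1/2,1/2]^k$. We treat two cases together.
\begin{itemize}
\item In the \emph{smooth case}, $\theta(K)<1$. We fix $\theta<1$, $\Pi_l$ and $T_l$ as in the definition of the exponent, and we set $r:=2$.
\item In the \emph{finite case}, $K$ and $r\geq2$ are arbitrary. We set $\theta:=0$, $T_l:=1$.
\end{itemize}
Choose $\rho>1$ with $\theta\rho<1$, taking $\rho=2$ in the finite case. For a large integer $j_0$, to be fixed below, and for $j\geq1$, set
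\[
\delta:=\frac12\left(\frac1\rho-\theta\right),\qquad l_j:=\lceil\rho^{j+j_0}\rceil,\qquad\epsilon_j:=2^{-l_j}.
\]

Let us describe the idea first. The memory is divided into levels. Level $j$ keeps track of a position and a velocity with precision $\epsilon_j$. It checks that they agree with those of level $j-1$, and that the velocity is close to $K$. A curve which corrupts level $j$, but no lower level, may exceed the allowed velocity by about $\epsilon_{j-1}$, until the next check is complete. Its gain is about $\epsilon_{j-1}T_{l_j}$, which is exponentially small in $l_j$ because $\theta\rho<1$. With a large alphabet, level $j$ occupies so few cells that corrupting it costs more than that.

\subsection{The levels}
Level $j$ acts once per period. Its period $P_j$ will be a multiple of $P_{j-1}$, and we write $p_j:=P_j/P_1$. Its \emph{state} consists of
\begin{itemize}
\item a velocity $v_j\in\epsilon_j\Z^k\cap[-1/2,1/2]^k$, which is never modified
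\item a position $X_j\in\epsilon_j\Z^k\cap[0,1)^k$, viewed as a point of $\R^k/\Z^k$
\item in the smooth case, a counter modulo $T_{l_j}$, and a workspace for $\Pi_{l_j}$.
\end{itemize}
In each period, level $j$ receives a copy of the state which level $j-1$ had at the beginning of that period, if $j\geq2$. It then runs the following program, which aborts if the bits do not encode a state.
\begin{enumerate}
\item If $j\geq2$, require that $|v_j-v_{j-1}|\leq\epsilon_{j-1}$, and that $X_j$ be within $\epsilon_{j-1}$ of $X_{j-1}$ in $\R^k/\Z^k$.
\item Guess $\Delta\in\epsilon_j\Z^k$ with $|\Delta-p_jv_j|\leq2p_j\epsilon_j$, and replace $X_j$ by the fractional part of $X_j+\Delta$. If $j=1$, write the integer part, which lies in $\{-1,0,1\}^k$, in cell $1$.
\item In the smooth case, execute $\Pi_{l_j}$ on the workspace and add one to the counter. If the counter is now zero, require that the output be within $2\epsilon_j$ of $v_j$, then set the workspace to zero.
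\end{enumerate}
By Appendix \ref{programs}, whatever the value of $p_j\leq2^{l_j}$, this takes at most $C_1l_j$ bits and $2^{o(l_j)}$ instructions. In the finite case $C_1$ is a universal constant times $k$.

Now we turn this into a schedule. Let $m$ be the least even integer such that
\begin{equation}\label{m}
m\geq4k,\qquad m\geq\frac{20rC_1\rho}{(\rho-1)\delta}.
\end{equation}
Split every cell into two \emph{tracks} of $m/2$ bits, indexed by $\Z/2$. Set
\[
N_0:=0,\quad N_1:=1,\quad N_{j+1}:=N_j+\lceil2C_1l_j/m\rceil,\quad I_j:=\{N_{j-1}+1,\ldots,N_j\}.
\]
By (\ref{m}) we have $5r(N_{j+1}+1)\leq\delta l_j/2+O(j)$, hence
\begin{equation}\label{weights}
2^{-\delta l_j}=O\left(2^{-5r(N_{j+1}+1)}\right).
\end{equation}
Level $j$ writes only on track $j$ of the cells of $I_j\cup I_{j+1}$. It keeps its state in $I_{j+1}$. To receive the state of level $j-1$, it copies one track to the other in each cell of $I_j$.

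By swapping bits back and forth we may assume that each instruction of level $j$ involves a single cell, or two adjacent cells $n,n+1$. We give it the position $n$ of its first cell. The number of instructions is then bounded by some $S_j=2^{o(l_j)}$, which we take to be a non-decreasing sequence of powers of two. Set
\[
P_j:=4S_jQ_{N_{j+1}}.
\]
Then $P_j$ divides $P_{j+1}$. Also $\log P_j=o(l_j)$ as $l_j\to\infty$, uniformly in $j_0$. We fix $j_0$ so large that all the $\Pi_{l_j}$ are defined, $\epsilon_1<1/4$, and
\begin{equation}\label{alias}
7p_j\epsilon_{j-1}<1\quad\mbox{for all } j\geq2 .
\end{equation}

We call \emph{$j$-ticks} the times divisible by $P_j$. Cut the period between two $j$-ticks into rounds of length $Q_{N_{j+1}}$, numbered from $0$. Each round contains a slot of every position up to $N_{j+1}$. We assign the instructions to slots of their position, in the same way in every period:
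\begin{itemize}
\item the copy is made during round $0$ of level $j-1$, right after the $j$-tick
\item the $h$-th instruction of the program is executed in round $h$ of level $j$
\item one slot of position $1$ in the last round of level $1$ is an emission, and $\varsigma$ reads the vector written in cell $1$.
\end{itemize}
No level changes its state during its round $0$, so the copies are faithful. The gate of a slot is the composition of the instructions assigned to it; if there are several, they act on different tracks. We may take $M_n:=P_j$ for $n\in I_j$. This is $2^{o(n)}$, because $l_j=O(n)$ for $n\in I_j$.

In the smooth case there are no tests. In the finite case the test $Z_n$, for $n=N_{j+1}$, requires that $\dist(v_j,K)\leq\epsilon_j$, and the other tests are void.

\subsection{}
\begin{lemma}\label{software}
The switched system given by Proposition \ref{hardware} for this schedule realizes $K$, with $p=P_1$.
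\end{lemma}
\proof
\textbf{Property (R2).}
Take $v\in K$, and denote by $[x]_j$ a nearest point to $x$ in $\epsilon_j\Z^k$. Put $v_j=[v]_j$, and $X_j=[hp_jv]_j$ modulo $\Z^k$ at time $hP_j$. Let $\Delta$ be $[(h+1)p_jv]_j-[hp_jv]_j$. In the smooth case, start with zero counters and workspaces, and repeat a run of $\Pi_{l_j}$ whose output is within $\epsilon_j$ of $v$. All requirements and tests are met, so this is an execution. The sum of its steps before time $hP_1$ is the integer part of $[hv]_1$. Now apply Proposition \ref{hardware} (i).

\textbf{Property (R1).}
Take a pseudo-orbit, with the sets, letters and residues of Proposition \ref{hardware} (ii). Set
\[
x_0(t):=\sum_{t'<t}s_{\sigma_{t'}},\qquad L_j:=\sum_{i\leq j}(2T_{l_i}+2)P_{i+1}.
\]
We say $t$ is \emph{$j$-regular} if all times within $L_j$ of $t$ lie in $G_{N_{j+1}+1}$. On such a window the levels $1,\ldots,j$ run their programs correctly, the ticks being read off the residues. So $v_j$ is the same at all $j$-ticks of the window. In the smooth case, the window contains a reset of the workspace, followed by $T_{l_j}$ executions of $\Pi_{l_j}$ and a check of the output. In the finite case it contains a test. Either way,
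\begin{equation}\label{nearK}
\dist(v_j,K)\leq3\epsilon_j .
\end{equation}
Note also that every time within $P_j$ of a $j$-regular time is $(j-1)$-regular, for $j\geq 2$.

Put $\epsilon_0:=1$. We construct, by induction on $j\geq1$, a map $x_j$ from the $j$-regular times to $\R^k$, such that
\begin{itemize}
\item[(a)] $x_j\equiv X_j$ modulo $\Z^k$ at the $j$-ticks
\item[(b)] $|P_1(x_j(t+1)-x_j(t))-v_j|\leq2\epsilon_j$ if $t$ and $t+1$ are $j$-regular
\item[(c)] $|x_j-x_{j-1}|\leq6p_j\epsilon_{j-1}$.
\end{itemize}
Let $t$ be $j$-regular, and let $t^-\leq t<t^+$ be the adjacent $j$-ticks. We define $x_j$ at $t^\pm$ and interpolate linearly. Let $\Delta$ be the vector guessed by level $j$ between $t^-$ and $t^+$.

For $j=1$, put $x_1(t^\pm):=x_0(t^\pm)+X_1(t^\pm)$. The only non-zero step in the period is the integer part of $X_1(t^-)+\Delta$. So $x_1(t^+)-x_1(t^-)=\Delta$, and (a), (b), (c) follow.

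For $j\geq2$, let $x_j(t^\pm)$ be the lift of $X_j(t^\pm)$ which lies within $\epsilon_{j-1}$ of $x_{j-1}(t^\pm)$. It exists by requirement (1) of the program. The vector $x_j(t^+)-x_j(t^-)-\Delta$ lies in $\Z^k$. By (b) for $j-1$, its norm is at most
\[
2\epsilon_{j-1}+2p_j\epsilon_{j-1}+p_j|v_j-v_{j-1}|+2p_j\epsilon_j\leq7p_j\epsilon_{j-1}.
\]
So it vanishes, by (\ref{alias}), which proves (b). Between $t^-$ and $t^+$ the increments of $x_j$ and $x_{j-1}$ differ by at most $5\epsilon_{j-1}/P_1$ per unit time, which proves (c).

Now let $J(t)$ be the largest $j$ such that $t$ is $j$-regular, or $0$ if there is none. Set $x(t):=x_{J(t)}(t)$. Since $J(0)=J(T)=0$, we have $x(T)-x(0)=x_0(T)$. For a given $t$, let $j$ be the smaller of $J(t)$ and $J(t+1)$. By (b) and (\ref{nearK}), the vector $x_j(t+1)-x_j(t)$ lies within $5\epsilon_j$ of $K/P_1$; this is also true if $j=0$. So, by (c),
\[
\dist\left(x(t+1)-x(t),K/P_1\right)\leq11\sum_{i>j}p_i\epsilon_{i-1}.
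\]
An index $i$ occurs in this sum only if $t$ or $t+1$ is not $i$-regular. The number of times in $\{0,\ldots,T\}$ which are not $i$-regular is at most $(2L_i+1)(U_i+2)$, where $U_i:=\#(\{0,\ldots,T\}\setminus G_{N_{i+1}+1})$. Summing over $t$, and using the convexity of $K$, we get
\[
\dist\left(x_0(T),\frac{T}{P_1}K\right)\leq22\sum_{i\geq1}p_i\epsilon_{i-1}(2L_i+1)(U_i+2).
\]
We have $p_i\epsilon_{i-1}L_i\leq2^{-(2\delta-o(1))l_i}=O(2^{-\delta l_i})$. So, by (\ref{weights}) and (\ref{faults}), the right-hand side is at most a constant times $1+E$.
\qed

\subsection{Proof of Theorem \ref{smooth}}
In the smooth case there are no tests, so the system of Lemma \ref{software} is of class $C^\infty$. Proposition \ref{metric} yields the first statement.

Conversely, let $K$ be the stable ball of a $C^\infty$ metric on $M$. We must show that $\theta(K)\leq1$. After scaling by a power of $2$, the injectivity radius exceeds $3$. Let $\omega$ be a smooth closed one-form with values in $\R^k$, whose integral over any closed curve is the class of that curve. For $T\geq1$, let $K_T$ be the convex hull of the vectors $T\inv\int_\gamma\omega$, where $\gamma$ is an arc of length at most $T$.

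Closing $\gamma$ with an arc of bounded length, we see that $K_T$ lies within $O(1/T)$ of $K$. On the other hand, let $\gamma$ be a closed curve, run periodically with unit speed. Then $[\gamma]/\length(\gamma)$ is the average of $T\inv\int\omega$ over the sub-arcs of length $T$, so it lies in the closure of $K_T$. The closed convex hull of these vectors is $K$. Hence the Hausdorff distance from $K_T$ to $K$ is $O(1/T)$.

Take smooth functions $D$ and $\Omega$ on $M\times M$ such that
\begin{itemize}
\item if $d(x,y)\leq2$, then $D(x,y)=d(x,y)^2$, and $\Omega(x,y)$ is the integral of $\omega$ along the shortest geodesic from $x$ to $y$
\item if $d(x,y)\geq2$, then $D(x,y)\geq4$.
\end{itemize}
Cover $M$ by finitely many closed coordinate cubes, and consider the points with coordinates in $2^{-l}\Z$. By Lemma \ref{evaluate}, $D$ and $\Omega$ can be evaluated at pairs of such points, within $2^{-l}$, using $O(l)$ bits and $2^{o(l)}$ instructions.

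Set $T=2^l$. Our program holds a counter, a current point $x$, and $k+1$ sums. At each execution it guesses a point $y$, and requires that the computed value of $D(x,y)$ be at most $1+C2^{-l}$. It then adds $\Omega(x,y)/T$ to the current sum, and replaces $x$ by $y$. Every $T$ executions it passes to the next sum, and each sum begins with a guess of $x$. After $(k+1)T$ executions it outputs a convex combination of the sums, with guessed weights in $2^{-l}\Z$.

Each sum comes from an arc of length $T+O(1)$, so every output is within $O(2^{-l})$ of $K$. If $C$ is large enough, any arc of length at most $T$, sampled at unit intervals and rounded, is accepted. So, by Carath\'eodory's theorem, every point of $K_T$ is within $O(2^{-l})$ of an output. Shifting $l$ by a constant, we reach precision $2^{-l}$ with $O(2^l)$ executions. Thus $\theta(K)\leq1$.
\qed

\subsection{Proof of Theorem \ref{finite}}\label{entropy}
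In the finite case $\rho=2$, $\delta=1/4$, and $C_1$ is a universal multiple of $k$. So, by (\ref{m}), $m$ is at most a universal multiple of $rk$. Lemma \ref{software} and Proposition \ref{metric} give the first statement in every dimension at least $3m+5$.

For the second statement, which is void if $k=1$, we use a classical count (see \cite{Bronshtein}). Any non-empty open set of bodies contains a body with smooth, positively curved boundary. For small $\epsilon$, that body has at least $c\,\epsilon^{-(k-1)/2}$ disjoint pairs of opposite caps of height $\epsilon$. Cutting off any collection of these pairs, we find in our open set $\exp(c\,\epsilon^{-(k-1)/2})$ bodies at mutual distance at least $c\,\epsilon$, for some $c>0$. Therefore a set of bodies is nowhere dense if it can be covered, for a sequence $\epsilon\to0$, by $\exp(o(\epsilon^{-(k-1)/2}))$ balls of radius $\epsilon$.

Fix a smooth metric $g_0$ on $M$, and an integer $q$. The metrics $g\geq g_0/q$ with $C^r$ norm at most $q$ can be covered by $\exp(O(\epsilon^{-\dim M/r}))$ balls of radius $\epsilon$ in the $C^0$ norm (\cite{KT}). On this set the stable ball is a Lipschitz function of $g$ for the $C^0$ norm. So, if $\dim M<r(k-1)/2$, the stable balls of these metrics form a nowhere dense set. It remains to take the union over $q$.
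\qed

\section{Examples}\label{ex}
In this section we prove Corollary \ref{examples}.

\subsection{}
Suppose a norm can be evaluated on bounded sets, within $2^{-l}$, with $O(l)$ bits and $2^{o(l)}$ instructions. Then its unit ball has exponent $0$: guess a dyadic vector, require that its computed norm be at most $1$, and output it.

For a norm which is $C^\infty$ away from the origin, we smooth it near the origin without changing the set where it is at most $1$, and use Lemma \ref{evaluate}. For the $\ell^p$ norm, we write $O(l)$ digits of $p$ into the program, and sum the series of the logarithm and the exponential. For $\sum2^{-j}|f_j|$, we write $O(l)$ digits of each of the first $l+O(1)$ forms into the program, and add the terms one at a time.

The last example shows how far we are from two degrees of freedom. For $k=2$, any countable set of at least two lines through the origin is the exact set where the stable norm of some $C^\infty$ metric fails to be differentiable. For instance, a stable norm may be differentiable in all rational directions, and have a corner in every direction of slope $\sqrt2+q$ with $q$ rational.

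\subsection{}
Let $K$ be a semi-algebraic body. It is the closure of a finite union of sets of the form $\{f_1>0,\ldots,f_h>0\}$, where the $f_i$ are real polynomials. Let $K^\eta$ be the union of the corresponding sets $\{f_1\geq\eta,\ldots,f_h\geq\eta\}$. The Hausdorff distance from $K^\eta$ to $K$ is a semi-algebraic function of $\eta$ which tends to zero with $\eta$. So it is at most $2^{-l-1}$ for $\eta=2^{-Cl}$, if $C$ and $l$ are large.

Now guess a point in a grid of mesh $\eta^2$, evaluate the polynomials within $\eta/4$, and require that, for one of the sets, all the computed values be at least $\eta/2$. The outputs lie in $K$, and approximate every point of $K^\eta$. Thus $\theta(K)=0$.

\subsection{}
Let $k\geq2$. If $\theta(K)$ is finite, there is an integer $q$ such that, for all $l\geq q$, the body $K$ is within $2^{-l}$ of some $\mathrm{Out}(\Pi,T)$, where $\Pi$ has at most $ql$ bits and $2^{l/4}$ instructions, and $T\leq2^{ql}$. There are only $\exp(O(l2^{l/4}))$ such pairs $(\Pi,T)$. By the count in Paragraph \ref{entropy}, the bodies which share a given $q$ form a nowhere dense set. So a generic body has infinite exponent, and Theorem \ref{smooth} applies.
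\qed

\appendix

\section{What we need to know about programs}\label{programs}
Setting, copying, swapping and negating bits, and replacing a bit by its conjunction with another, are instructions. So a Turing machine which runs in space $O(l)$ and in time polynomial in $l$ can be simulated by a program with $O(l)$ bits and polynomial size: keep two copies of the configuration, and compute each one from the other, place by place. This covers the addition, multiplication, rounding and comparison of numbers with $O(l)$ binary digits, with universal constants. To make an assignment conditional, compute both outcomes and select one. To make a requirement conditional, require an implication.

A table with $S\leq 2^{O(l)}$ entries of $O(l)$ bits can be consulted with $O(l)$ bits and $S\,l^{O(1)}$ instructions, by comparing the argument with each index in turn.

\begin{lemma}\label{evaluate}
Let $f$ be a $C^\infty$ function on $[0,1]^n$. There are programs with $O(l)$ bits and size $2^{o(l)}$ which evaluate $f$, within $2^{-l}$, at the points with coordinates in $2^{-l}\Z$.
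\end{lemma}
\proof
Fix an integer $q$. For large $l$, the Taylor polynomials of degree $2q$ at the points of the grid of mesh $2^{-\lceil l/q\rceil}$ approximate $f$ within $2^{-l-1}$ on the adjacent cubes. Put their coefficients, with $2l$ digits after the point, in tables. Compute the monomials one after the other, with the same precision, and add them up. Once $l$ is large enough, depending on $q$, the total error is less than $2^{-l}$, the size is at most $2^{2nl/q}$, and the number of bits is at most $Cl$, where $C$ depends only on $n$. Now let $q$ tend to infinity slowly enough with $l$.
\qed

\section{A smooth clock}\label{clock}
The clock is an adding machine, built from nested discs as in \cite{BF}, with rapidly growing periods as in \cite{AK}. What we need is a lower bound on the distance between its states.

\begin{lemma}\label{adding}
Let $M_n\geq2$ be integers such that $M_n$ divides $M_{n+1}$ and $M_n=2^{o(n)}$. Then there exist
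\begin{itemize}
\item a compactly supported $C^\infty$ diffeomorphism $R$ of $\R^2$
\item a point $o\in\R^2$
\item a non-increasing sequence $\delta_n=2^{-o(n)}$
\end{itemize}
such that $R^u(o)$ and $R^{u'}(o)$ are at least $\delta_n$ apart whenever $u\not\equiv u'\pmod{M_n}$.
\end{lemma}
\proof
First we choose the periods. Set $\alpha_0:=0$ and
\[
\alpha_{j+1}:=\frac{\alpha_j}{2}+\sup_{n\geq2^{j}}\frac{\log M_n}{n},
\]
so $\alpha_j\to0$. Take integers $g_j\geq2$ which tend to infinity so slowly that $g_j^2\alpha_{j+1}\to0$. Define
\[
n_0=\tau_0:=1,\qquad n_{j+1}:=g_j^2n_j,\qquad\tau_{j+1}:=M_{n_{j+1}}\tau_j^{g_j}.
\]
By induction, $\log\tau_j\leq\alpha_jn_j$. So, for $n_j\leq n<n_{j+1}$, the integer $M_n$ divides $\tau_{j+1}$, and $\log\tau_{j+1}\leq g_j^2\alpha_{j+1}n=o(n)$. Set $r_j:=4^{-j}/\tau_j\geq\tau_j^{-3}$, and $\delta_n:=r_{j+1}$ for $n_j\leq n<n_{j+1}$.

We construct area-preserving diffeomorphisms $R_j$, and nested closed round discs $D_j$ of radius $r_j$, such that
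\begin{itemize}
\item the sets $R_j^u(D_j)$, $0\leq u<\tau_j$, are at mutual distance at least $r_j$
\item $R_j$ is an isometry on each of them
\item $R_j^{\tau_j}$ is the identity on $D_j$.
\end{itemize}
Start with the identity and the unit disc. Given $R_j$ and $D_j$, put $q:=\tau_{j+1}/\tau_j\geq 2$. Let $h_j$ rotate the circle of radius $xr_j$ concentric with $D_j$ by the angle $2\pi\varphi(x)/q$. Here $\varphi$ is a fixed smooth function, equal to $1$ on $[0,3/4]$ and to $0$ on $[7/8,\infty)$. Set $R_{j+1}:=R_j\circ h_j$. Let $D_{j+1}$ be a disc of radius $r_{j+1}=r_j/(4q)$, centered at distance $r_j/2$ from the center of $D_j$. The return map of $R_{j+1}$ to $D_j$ is $h_j$, and the centers of the $q$ images of $D_{j+1}$ under $h_j$ are at least $2r_j/q=8r_{j+1}$ apart. So the three properties hold for $j+1$.

Since $R_j$ is an isometry on $D_j$, for every $s$ the $C^s$ norm of $R_{j+1}-R_j$ is $O(r_j^{-s}/q)=O(\tau_j^{3s+1-g_j})$. This is summable, so the $R_j$ converge in $C^\infty$ to a map $R$. It preserves area and is the identity outside $D_0$, hence it is a diffeomorphism. It agrees with $R_j$ outside $D_j$, so $R^u(D_j)=R_j^u(D_j)$ for all $u$. We take for $o$ the common point of the $D_j$.
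\qed

\section{From switched systems to metrics}\label{metrics}
Here we prove Proposition \ref{metric}. Let $\|\cdot\|$ be the norm with unit ball $K$.

\subsection{Normalization}
Replace the symbols by the words of length $pq$. To a word we attach the composition of its maps, the sum of its functions $W_\sigma$ along the orbit, and twice the sum of its steps. A pseudo-orbit of the new system yields one of the old system with the same cost. So, with $\lambda:=2q$, the new system satisfies
\begin{equation}\label{run}
\Big\|\sum_{t<T}s_{\sigma_t}\Big\|\leq\lambda T+C_0(1+E),
\end{equation}
where $C_0$ does not depend on $q$. Its free orbits in $Z$ have all mean steps in $\lambda K$. We choose $q$ so that $\lambda\geq C_0$. Adding coordinates on which the maps act trivially, we assume $\dim M=d+3$.

Next we take the product with a horseshoe, to separate the symbols. Let $J_\sigma$, $\sigma\in\Sigma$, be disjoint compact intervals in the interior of a compact interval $J$. Let $a_\sigma$ be the increasing affine map from $J_\sigma$ onto $J$. Let $B$ be a closed ball in $\R^d$ with $Z$ in its interior. Set
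\[
D_\sigma:=J_\sigma\times J\times B,\qquad\hat F_\sigma:=a_\sigma\times a_\sigma\inv\times F_\sigma .
\]
The sets $D_\sigma$ are pairwise disjoint, and so are the sets $\hat F_\sigma(D_\sigma)$. Every sequence of symbols is followed by an orbit of the horseshoe. So each free orbit in $Z$ lifts to an orbit of the maps $\hat F_\sigma$, which stays in fixed compact subsets of the interiors of the $D_\sigma$. We view $W_\sigma$ as a function on $D_\sigma$.

\subsection{The metric}
Take a chart $\R^{d+2}\times(-1,1)$ inside an embedded ball of $M$. Let $S$ be a closed ball in $\R^{d+2}\times\{0\}$ whose interior contains all the $D_\sigma$ and $\hat F_\sigma(D_\sigma)$. There exist immersions $\Psi_\sigma\co D_\sigma\times[0,1]\to M$ such that
\begin{itemize}
\item $\Psi_\sigma(z,t)=(z,t)$ for $t$ near $0$, and $\Psi_\sigma(z,t)=(\hat F_\sigma(z),t-1)$ for $t$ near $1$
\item the \emph{tubes} $\Psi_\sigma(D_\sigma\times(0,1))$ are embedded, pairwise disjoint, and disjoint from $S$
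\item the arcs $\Psi_\sigma(z,\cdot)$, closed up in $S$, have homology class $s_\sigma$.
\end{itemize}
Indeed $s_\sigma$ is even, so it is represented by an orientation-preserving loop. Join the center of $D_\sigma$ to its image by an arc which follows this loop, leaving $S$ upwards and returning from below. By general position these arcs may be taken embedded and disjoint. Near both ends, shrink $D_\sigma$ by homotheties until it fits in a thin tubular neighborhood of the arc. The two ends can then be joined, because $\hat F_\sigma$ preserves orientation.

Let $U$ be the union of the interiors of the tubes, together with the points of $S$ which are interior to some $D_\sigma$ and to some $\hat F_{\sigma'}(D_{\sigma'})$. This is an open set. It carries a function $t$ with values in $\R/\Z$, and a vector field $V=\partial/\partial t$. After their first step, the lifted free orbits give orbits of $V$ which stay in a compact set $U_0\subset U$.

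Let $g_0$ be a smooth metric on $M$. Let $\varphi\geq0$ be a smooth function with compact support in $(0,1)$ and integral $1$. Define a function and a degenerate quadratic form on $U$ by
\[
f(\Psi_\sigma(z,t)):=\lambda+C_0\varphi(t)W_\sigma(z),\qquad g^\perp(w):=g_0(w-dt(w)V).
\]
Take open sets $U_1,U_2$ with $U_0\subset U_1\Subset U_2\Subset U$. Take smooth non-negative functions $\chi$ and $\psi$ on $M$, such that $\chi$ has compact support in $U$ and equals $1$ on $U_2$, while $\psi$ equals $0$ on $U_0$ and $1$ outside $U_1$. For a large number $\mu$, set
\[
g:=\chi\left(f^2dt^2+\mu\,g^\perp\right)+\mu\,\psi\,g_0 .
\]
This is a Riemannian metric of class $C^r$. Along a lifted free orbit, each passage through a tube has length $\lambda$. Closing long pieces of such orbits, we see that the stable ball of $g$ contains $K$.

\subsection{The lower bound}
Let $\omega$ be a closed one-form with values in $\R^k$ which computes homology classes and vanishes in the chart.

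\begin{lemma}\label{inside}
There is a constant $C_2$ such that, for all large $\mu$, every piecewise smooth arc $\gamma$ in $U_2$ satisfies $\|\int_\gamma\omega\|\leq\length_g(\gamma)+C_2$.
\end{lemma}
\proof
Lift $t$ to a real function along $\gamma$. Cut $\gamma$ when $t$ first takes an integer value, and then each time $t$ reaches an integer different from its value at the last cut. The $i$-th complete piece consists of excursions which return to the end of the tube they entered by, followed by a crossing of one tube $\sigma_i$, in a direction $\varepsilon_i=\pm1$. In the tube $\sigma$ the form $\omega$ has a bounded primitive, equal to $0$ at one end and to $s_\sigma$ at the other. So $\int_\gamma\omega$ differs from $\sum\varepsilon_is_{\sigma_i}$ by a bounded amount, independent of $\mu$.

Let $z_i\in D_{\sigma_i}$ be the transverse coordinate of a point of the $i$-th crossing where $W_{\sigma_i}$ is minimal, and set $\ell_i:=\lambda+C_0W_{\sigma_i}(z_i)$. Let $b_i$ be the $g^\perp$-length of the $i$-th piece. The integral of $f|dt|$ over that piece is at least $\ell_i$. So, by Minkowski's inequality, its $g$-length is at least $(\ell_i^2+\mu b_i^2)^{1/2}$.

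Call $z_i$ and $\hat F_{\sigma_i}(z_i)$ the entry and the exit of the crossing if $\varepsilon_i=1$, and the other way round if $\varepsilon_i=-1$. Let $d_i$ be the distance in $S$ from the exit of crossing $i$ to the entry of crossing $i+1$. Projecting $\gamma$ to $S$ along $V$ joins these two points by a path of length $O(b_i+b_{i+1})$. The $d_i$ and the $\ell_i$ are bounded. Therefore
\begin{equation}\label{pieces}
\length_g(\gamma)\geq\sum\ell_i+\mu'\sum d_i^2,
\end{equation}
where $\mu'$ tends to infinity with $\mu$.

Call $(i,i+1)$ a \emph{reversal} if $\varepsilon_i\neq\varepsilon_{i+1}$. If $\sigma_i=\sigma_{i+1}$, the two crossings cancel in homology. Otherwise $d_i\geq d_*$ for some fixed $d_*>0$, since the $D_\sigma$ are disjoint and so are their images. We take $\mu$ so large that $\mu'\geq C_0$ and $\mu'd_*^2\geq C_0$.

Remove a maximal family of disjoint cancelling reversals, and cut the sequence at the remaining reversals, none of which is cancelling. What is left is a collection of runs of consecutive crossings with constant direction. Each run, read in the direction of $V$, is a pseudo-orbit whose jumps are at most the $d_i$. By (\ref{run}), the norm of its total step is at most $C_0$ plus its share of the right-hand side of (\ref{pieces}). The number of runs is at most one plus the number of removed pairs and cuts. Each removed pair and each cut contributes at least $C_0$ to (\ref{pieces}), through terms which belong to no run. Hence $\|\sum\varepsilon_is_{\sigma_i}\|\leq\length_g(\gamma)+C_0$.
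\qed

Now let $\gamma$ be any closed curve in $M$. Outside $U_1$ we have $g\geq\mu g_0$. So if $\gamma$ avoids $U_1$, and $\mu$ is large, then $\length_g(\gamma)\geq\|[\gamma]\|$. Otherwise, consider the maximal sub-arcs of $\gamma$ which avoid $U_1$ and are not contained in $U_2$. Their $g_0$-lengths are bounded from below by the distance from $U_1$ to $M\setminus U_2$. So, for large $\mu$, each of them has $g$-length at least $\|\int\omega\|+C_2$. They alternate with arcs contained in $U_2$, to which Lemma \ref{inside} applies.

In all cases $\length_g(\gamma)\geq\|[\gamma]\|-C_2$. Thus the stable ball of $g$ is contained in $K$, and Proposition \ref{metric} is proved.
\qed

{\small
\begin{thebibliography}{MNS26}

\bibitem[AK70]{AK} D. V. Anosov, A. B. Katok, \emph{New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc. 23 (1970).

\bibitem[BB06]{BB} I. Babenko, F. Balacheff, \emph{Sur la forme de la boule unit\'e de la norme stable unidimensionnelle}, Manuscripta Math. 119 (2006), 347--358.

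\bibitem[Ba90]{Bangert90} V. Bangert, \emph{Minimal geodesics}, Ergodic Theory Dynam. Systems 10 (1990).

\bibitem[Ba94]{Bangert94} V. Bangert, \emph{Geodesic rays, Busemann functions and monotone twist maps}, Calc. Var. Partial Differential Equations 2 (1994), 49--63.

\bibitem[BF76]{BF} R. Bowen, J. Franks, \emph{The periodic points of maps of the disk and the interval}, Topology 15 (1976).

\bibitem[Br76]{Bronshtein} E. M. Bronshtein, \emph{$\varepsilon$-entropy of convex sets and functions}, Siberian Math. J. 17 (1976).

\bibitem[BIK97]{BIK} D. Burago, S. Ivanov, B. Kleiner, \emph{On the structure of the stable norm of periodic metrics}, Math. Res. Lett. 4 (1997), 791--808.

\bibitem[G86]{Gacs} P. G\'acs, \emph{Reliable computation with cellular automata}, J. Comput. System Sci. 32 (1986).

\bibitem[H32]{Hedlund} G. A. Hedlund, \emph{Geodesics on a two-dimensional Riemannian manifold with periodic coefficients}, Ann. of Math. 33 (1932).

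\bibitem[HS66]{HS} F. C. Hennie, R. E. Stearns, \emph{Two-tape simulation of multitape Turing machines}, J. ACM 13 (1966).

\bibitem[HM10]{HM} M. Hochman, T. Meyerovitch, \emph{A characterization of the entropies of multidimensional shifts of finite type}, Ann. of Math. 171 (2010).

\bibitem[J09]{Jotz} M. Jotz, \emph{Hedlund metrics and the stable norm}, Differential Geom. Appl. 27 (2009).

\bibitem[KT59]{KT} A. N. Kolmogorov, V. M. Tikhomirov, \emph{$\varepsilon$-entropy and $\varepsilon$-capacity of sets in function spaces}, Uspekhi Mat. Nauk 14 (1959).

\bibitem[MPS10]{MPS} E. Makover, H. Parlier, C. J. Sutton, \emph{Constructing metrics on a $2$-torus with a partially prescribed stable norm}, arXiv:1010.1265.

\bibitem[Mn92]{Mane92} R. Ma\~n\'e, \emph{On the minimizing measures of Lagrangian dynamical systems}, Nonlinearity 5 (1992), 623--638.

\bibitem[MNS26]{MNS} F. C. Marques, A. Neves, A. Sun, \emph{Rigidity and non-rigidity of the stable norm on $T^n$}, arXiv:2608.15376.

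\bibitem[Mt97]{gafa} D. Massart, \emph{Stable norms of surfaces: local structure of the unit ball at rational directions}, Geom. Funct. Anal. 7 (1997).

\bibitem[Mt08]{AvsM} D. Massart, \emph{Aubry sets vs Mather sets in two degrees of freedom}, arXiv:0803.2647.

\bibitem[Mt11]{HDR} D. Massart, \emph{Syst\`emes lagrangiens et fonction $\beta$ de Mather}, arXiv:1102.1264.

\bibitem[MS09]{MS} D. Massart, A. Sorrentino, \emph{Differentiability of Mather's average action and integrability on closed surfaces}, arXiv:0907.2055.

\bibitem[Mr90]{Mather90} J. N. Mather, \emph{Differentiability of the minimal average action as a function of the rotation number}, Bol. Soc. Brasil. Mat. 21 (1990).

\bibitem[Mr91]{Mather91} J. N. Mather, \emph{Action minimizing invariant measures for positive definite Lagrangian systems}, Math. Z. 207 (1991).

\bibitem[Mo91]{Moore} C. Moore, \emph{Generalized shifts: unpredictability and undecidability in dynamical systems}, Nonlinearity 4 (1991).

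\bibitem[N26]{Nguyen} H. Nguyen, \emph{Minimal foliations, codimension-one stable norms, and a question of Bangert}, arXiv:2608.18428.

\bibitem[SBR02]{SBR} M. Sapir, J.-C. Birget, E. Rips, \emph{Isoperimetric and isodiametric functions of groups}, Ann. of Math. 156 (2002).

\bibitem[T17]{Tao} T. Tao, \emph{On the universality of potential well dynamics}, arXiv:1707.02389.

\end{thebibliography}
}

\end{document}
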